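\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\KK}{\mathbb K}
\newcommand{\HH}{\mathbb H}
\newcommand{\A}{\mathscr A}
\newcommand{\B}{\mathscr B}
\newcommand{\F}{\mathscr F}
\newcommand{\G}{\mathscr G}
\newcommand{\N}{\mathscr N}
\newcommand{\R}{\mathscr R}
\newcommand{\U}{\mathscr U}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\bs}{\backslash}
\newcommand{\Perp}{\operatorname{Perp}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Rea}{\operatorname{Re}}

\title{Lengths of common perpendiculars and arithmeticity\\
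in real and complex hyperbolic geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M$ be a real or complex hyperbolic orbifold with finite volume and real
dimension at least $5$. Let each of $A^-$ and $A^+$ be a point, a cusp
neighbourhood or a totally geodesic hypersurface of $M$. We prove that the
number of distinct lengths of the common perpendiculars from $A^-$ to $A^+$ has
the smallest possible exponential growth rate if and only if $M$ is arithmetic
of the simplest type and $A^\pm$ are rational. This is a higher dimensional
analog, with an exponential gap, of the characterisations of arithmetic surfaces
conjectured by Sarnak and Schmutz. It covers compact $M$, and extends to
dimension $4$ when $M$ has a cusp.
\end{abstract}

\section{Introduction}

Let $\KK$ be $\RR$ or $\CC$, and let $\nu=\dim_\RR\KK$. Let
$M=\Ga\bs\HH^n_\KK$ be a hyperbolic orbifold with finite volume and maximal
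sectional curvature $-1$, where $\Ga$ acts holomorphically if $\KK=\CC$. The
critical exponent of $\Ga$ is $\delta=\nu(n+1)-2$. Let each of $A^-$ and $A^+$
be a point, a Margulis cusp neighbourhood, or a properly immersed totally
geodesic $\KK$-hypersurface with finite volume. Let $\Perp(A^-,A^+,t)$ be the
set of common perpendiculars from $A^-$ to $A^+$ whose length $\ell(\alpha)$ is
at most $t$.

Parkkonen and Paulin proved that, counted with multiplicities, these common
perpendiculars number asymptotically $Ce^{\delta t}$ \cite{PaP1}, and that they
equidistribute in $T^1M$ \cite{PaP2}. These laws are the same whether or not $M$
is arithmetic. We show that arithmeticity is detected by the number of
\emph{distinct} lengths,
\[
\N(t)=\#\{\ell(\alpha):\alpha\in\Perp(A^-,A^+,t)\}\,.
\]

Recall that $M$ is \emph{arithmetic of the simplest type} if $\Ga$ is
commensurable with the group of integral automorphisms of a quadratic form over
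a totally real field, or of a Hermitian form over a CM field. The subset $A^\pm$
is \emph{rational} if it is defined by a vector over this field (see Section
\ref{sec:back}). In such an orbifold, the rational points are dense, and the
cusp neighbourhoods and hypersurfaces as above are always rational. We assume
throughout that
\begin{equation}\label{eq:dim}
\dim_\RR M\geq5\,,\quad\text{or}\quad \dim_\RR M=4\text{ and $M$ is not compact.}
\end{equation}

\begin{theo}\label{theo:main}
\emph{(1)} If $M$ is arithmetic of the simplest type and $A^-,A^+$ are rational,
then $\N(t)=e^{\nu t+o(t)}$. Furthermore, the lengths have \emph{bounded
clustering}: the number of distinct lengths in $[t,t+e^{-\nu t}]$ is bounded
independently of $t$.

\emph{(2)} In every other case, there exists $c>0$ such that
$\N(t)\geq e^{(\nu+c)t}$ for all large $t$.
\end{theo}

Thus the mean multiplicity of the lengths is $e^{(\delta-\nu)t+o(t)}$ in the
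first case, and exponentially smaller in the second. Bounded clustering implies
$\N(t)=O(e^{\nu t})$. Taking $A^-=A^+=\{p\}$, we obtain the following statement
on geodesic loops.

\begin{coro}
The following assertions are equivalent.

\emph{(1)} The orbifold $M$ is arithmetic of the simplest type.

\emph{(2)} The lengths of the geodesic loops at some point of $M$ have bounded
clustering.

\emph{(3)} The geodesic loops at some point of $M$ satisfy
$\liminf_{t\to+\infty}\frac1t\ln\N(t)\leq\nu$.
\end{coro}

For closed geodesics on surfaces, this question is classical. Luo and Sarnak
\cite{LS} proved bounded clustering for arithmetic surfaces. Sarnak \cite{Sar}
conjectured the converse, and Schmutz \cite{Sch} conjectured that linear growth
of the set of traces already forces arithmeticity. For noncompact surfaces,
these conjectures were proved by Geninska and Leuzinger \cite{GeL} and by Hao
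\cite{Hao} respectively, using parabolic elements. Bogachev \cite{Bog} recently
proved Sarnak's related conjecture on positive trace gaps. Some nonarithmetic
surfaces do have exponentially large mean multiplicities \cite{BCDT}, so that
the value of the exponent matters.

Hao \cite[\S 1]{Hao} asked for versions in higher dimension, with a suitable
replacement of the trace. Theorem \ref{theo:main} gives one, in which common
perpendiculars replace closed geodesics. It applies for instance to the
nonarithmetic manifolds of \cite{GPS} in every dimension at least $5$, and to
the nonarithmetic lattice of $\operatorname{PU}(3,1)$ of \cite{DM}. A Euclidean
counterpart is Götze's theorem \cite{Got} on the gaps between the values of
irrational positive definite forms in at least $5$ variables. Our proof does not
treat closed geodesics, nor the dimensions excluded by \eqref{eq:dim}, and gives
no explicit value of $c$.

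We deduce Theorem \ref{theo:main} (2) from the following result on matrix
coefficients. Here $G$ is $\operatorname{SO}_0(n,1)$ or $\operatorname{SU}(n,1)$,
acting on $V=\KK^{n+1}$ with its invariant form $\langle\cdot,\cdot\rangle$, and
$\Ga(T)=\{\ga\in\Ga:\|\ga\|\leq T\}$.

\begin{theo}\label{theo:coef}
Let $\Ga$ be a lattice in $G$ satisfying \eqref{eq:dim}, and let $x,y\in V$ be
nonzero. Unless $\Ga$ is arithmetic of the simplest type and $x,y$ are rational,
there exists $c>0$ with the following property. For all large $T$, the function
$\ga\mapsto|\langle\ga y,x\rangle|$ takes at least $T^{\nu+c}$ values on every
subset of $\Ga(T)$ with at least $(1-c)\,\#\Ga(T)$ elements.
\end{theo}

The proof goes as follows. If there are few values, a pigeonhole argument gives
an unusually short linear relation between vectors of $\Ga x$. This is the only
essential use of \eqref{eq:dim}. The Balog--Szemerédi--Gowers theorem then puts
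a large part of the orbit $\Ga y$ in a small approximate subgroup of $V$. In
Section \ref{sec:sums}, we prove that such a subgroup cannot be any smaller, and
that it is therefore almost stable under many elements of $\Ga$. The entries of
these elements generate a slowly growing ring. In Section \ref{sec:ring}, we
prove that slow growth forces small heights. This leaves room for only one place
at which $\Ga$ is unbounded, and we conclude in Section \ref{sec:proof}. The use
of a set of ratios in Section \ref{sec:ring} is borrowed from the sum-product
arguments of \cite{BKT} and, for its approximate form, of \cite{GKZ}.

\section{The geometric and arithmetic background}\label{sec:back}

We refer to \cite[Chap.~II.10]{BrH} for the projective models. Let
$\langle z,z'\rangle=-z_0\overline{z'_0}+\sum_{i=1}^nz_i\overline{z'_i}$ and
$q(z)=\langle z,z\rangle$. The space $\HH^n_\KK$ is the set of negative lines of
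$V$. Let $p_*=[1:0:\dots:0]$, and let $K$ be its stabiliser in $G$. We denote by
$|\cdot|$ the Euclidean norm and by $B(r)$ the Euclidean ball of radius $r$
centered at $0$. The operator norm satisfies
$\|g\|=\|g^{-1}\|=e^{d(p_*,\,gp_*)}$ for $g\in G$. We set
\[
\Delta=\dim_\RR V=\delta+2\qquad\text{and}\qquad m=\delta/\nu\,,
\]
so that $m=n-1$ if $\KK=\RR$, and $m=n$ if $\KK=\CC$. A subspace of $V$ is
\emph{hyperbolic} if it contains a negative vector. Its orthogonal is then
positive definite.

A nonzero vector $z$ defines a convex subset $D_z$ of $\HH^n_\KK$. It is the
point $[z]$ if $q(z)<0$, the hyperplane orthogonal to $z$ if $q(z)>0$, and the
horoball $\{[p]:|\langle p,z\rangle|^2\leq-q(p)\}$ if $q(z)=0$. For all nonzero
$x,y$, there is a positive multiple $\varphi$ of $\cosh$, $\sinh$ or $\exp$ such
that
\begin{equation}\label{eq:dist}
|\langle gy,x\rangle|=\varphi\big(d(D_x,gD_y)\big)
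\end{equation}
whenever this distance is positive. This is the case as soon as the left hand
side exceeds some constant $R_0$.

Let $\Ga$ be a lattice in $G$. Then $\#\Ga(T)\asymp T^\delta$ (see \cite{Rob}).
By volume comparison, any ball of radius $r$ contains $\ga p_*$ for
$O(e^{\delta r})$ elements $\ga\in\Ga$. By Borel's density theorem, every finite
index subgroup of $\Ga$ spans $\operatorname{End}_\KK(V)$.

\medskip
For a place $w$ of a number field $k$, we denote by $|\cdot|_w$ the absolute
value extending a usual one on $\QQ$, by $k_w$ the completion, and by $d_w$ the
local degree. If $k\subset\KK$, we denote by $w_0$ the place of this inclusion,
and we call \emph{$k$-form} of $V$ the $k$-span $V_k$ of a basis. The pair
$(k,V_k)$ is an \emph{arithmetic structure} for $\Ga$ if
\begin{itemize}
\item the field $k$ is totally real when $\KK=\RR$, and CM when $\KK=\CC$;
\item a positive multiple of $\langle\cdot,\cdot\rangle$ is $k$-valued on $V_k$,
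and is definite at every Archimedean place other than $w_0$;
\item a finite index subgroup of $\Ga$ preserves an $\mathscr O_k$-lattice of
$V_k$.
\end{itemize}
The lattice $\Ga$ is arithmetic of the simplest type if it has such a structure.
A vector $z$, its line and $D_z$ are then called \emph{rational} if $z$ is a
multiple of a vector of $V_k$. The following criterion is standard.

\begin{lemm}\label{lem:crit}
Let $k\subset\KK$ be a number field, and let $V_k$ be a $k$-form preserved by a
finite index subgroup $\Ga_0$ of $\Ga$. Then $(k,V_k)$ is an arithmetic
structure if and only if $\Ga_0$ is bounded at every place other than $w_0$. In
this case, we have $k=\QQ(\tr\Ga_0)$, and the rational lines are the images of
the rank one elements of the algebra $k[\Ga_0]$. In particular, they do not
depend on the arithmetic structure.
\end{lemm}

\begin{proof}
The condition is clearly necessary. Assume that it holds. An embedding
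$\sigma:k\to\CC$ fixing $\tr\Ga_0$ has unbounded traces, hence defines $w_0$.
When $\KK=\CC$, the traces are not all real by Zariski density. So $\sigma$ is
the inclusion, and $k=\QQ(\tr\Ga_0)$.

We have $\tr\ga^{-1}=\overline{\tr\ga}$ both in $G$ and in any bounded group.
Hence $k$ is stable under complex conjugation, and all its embeddings commute
with it. Thus $k$ is totally real or CM. The invariant sesquilinear forms make
up a line defined over $k$, so a positive multiple of
$\langle\cdot,\cdot\rangle$ is $k$-valued. Its other conjugates are invariant
under bounded absolutely irreducible groups, hence are definite. Being finitely
generated and bounded at all finite places, $\Ga_0$ preserves an
$\mathscr O_k$-lattice. Finally, $k[\Ga_0]=\operatorname{End}_k(V_k)$. Two
arithmetic structures may be compared on a common finite index subgroup.
\end{proof}

A cusp is rational, being the image of a power of $u-1$ for a unipotent
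$u\in\Ga_0$. A hyperplane with finite volume image in $M$ is rational, being
spanned by the images of $\ga-1$ for the commutators $\ga$ of its stabiliser in
$\Ga_0$.

By local rigidity \cite{GaR,Rag}, we may and will conjugate $\Ga$ in $G$ so that
its entries lie in a number field $F\subset\KK$, stable under complex
conjugation.

\begin{lemm}\label{lem:height}
There exists $C>0$ such that $\|\ga\|_w\leq C\|\ga\|^C$ for all $\ga\in\Ga$ and
all places $w$ of $F$. For all but finitely many $w$, the group $\Ga$ is
integral at $w$.
\end{lemm}

\begin{proof}
The second claim holds since $\Ga$ is finitely generated. Cut the segment
$[p_*,\ga p_*]$ into its excursions in the cusps and pieces of length at most
$1$. This writes $\ga=\ga_1\cdots\ga_j$ with
$\sum(1+\ln\|\ga_i\|)=O(1+\ln\|\ga\|)$, where each $\ga_i$ lies in a fixed
finite set or in one of finitely many unipotent subgroups of $\Ga$. The
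logarithms of the elements of such a subgroup generate a discrete additive group
of matrices over $F$. Hence the entries of a unipotent $\ga_i$ are fixed
polynomials in integers of size $O(\|\ga_i\|^C)$. The first claim follows by
submultiplicativity.
\end{proof}

We will often use the \emph{divisor bound}. Let $R$ be a finitely generated
subring of a number field, and let $C>0$. Uniformly in $a\in R-\{0\}$, there are
at most $T^{o(1)}$ factorisations $a=bb'$ with $b,b'\in R$ of height at most
$T^C$. This follows from the usual bound on the number of divisors of an ideal,
since $R$ has $(\ln T)^{O(1)}$ units of height at most $T^{2C}$. We only apply
it to values of fixed polynomials in the entries of elements of $\Ga(T^C)$,
whose heights are controlled by Lemma \ref{lem:height}.

\medskip
Our counting estimates rest on the following facts. If a unitary representation
$\Pi$ of $G$ has no almost invariant vectors, then there exist
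$\kappa_0\in\,]0,\delta[$ and a Sobolev norm $\|\cdot\|_l$ such that, for all
smooth vectors $v$,
\begin{equation}\label{eq:decay}
|(\Pi(g)v,v)|=O\big(\|g\|^{-\kappa_0}\|v\|_l^2\big)\,,
\end{equation}
see \cite[\S 3]{KM}. This applies to $L^2_0(\Ga\bs G)$ by \cite{Bek}. By
\cite[Prop.~III.1.11]{Mar}, it also applies to the representation induced from a
unitary representation of a lattice without almost invariant vectors.

Let $\pi$ be a unitary representation of $\Ga$, let $\Pi$ be the induced one,
and let $\phi$ be a vector with $(\pi(\ga)\phi,\phi)\geq0$ for all $\ga$. Let
$\chi\geq0$ be a smooth function with integral $1$, supported in a small
symmetric neighbourhood $\U$ of the identity of $G$. Set
$\tilde\phi(g)=\sum_\ga\chi(\ga^{-1}g)\pi(\ga)\phi$. Unfolding gives
$(\Pi(g)\tilde\phi,\tilde\phi)=\sum_\ga(\pi(\ga)\phi,\phi)\int_G\chi(h)\chi(\ga^{-1}hg)\,dh$.
Hence for every $E\subset G$,
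\begin{equation}\label{eq:unfold}
\sum_{\ga\in\Ga\cap E}(\pi(\ga)\phi,\phi)\leq
\int_{\U E\,\U}(\Pi(g)\tilde\phi,\tilde\phi)\,dg\,.
\end{equation}

\begin{lemm}\label{lem:count}
For every nonzero $z\in V$, there exist $\kappa\in\,]0,1[$ and $C>0$ such that
for all $T\geq1$, the following holds.

\emph{(1)} For every $\epsilon>0$ and every real linear form $\ell$ on $V$ of
norm $1$, at most $C(\epsilon^\kappa+T^{-\kappa})T^\delta$ elements
$\ga\in\Ga(T)$ satisfy $|\ell(\ga z)|\leq\epsilon T$.

\emph{(2)} For every $\epsilon\geq T^{-\kappa}$ and every nonzero $z'\in V$, at
most $C(\epsilon T/|z'|)^{\Delta-1}T^\delta$ elements $\ga\in\Ga(T)$ satisfy
$|\ga z-z'|\leq\epsilon T$.
\end{lemm}

\begin{proof}
Apply \eqref{eq:unfold} and \eqref{eq:decay} with $\pi$ trivial and $\U$ of
radius $T^{-\kappa_1}$, where $\kappa_1>0$ is small. We get
$\#(\Ga\cap E)=O(\vol(\U E\,\U)+T^{\delta-\kappa_1})$ for every set $E$ of
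elements of norm at most $T$. Multiplying $g\in E$ by $\U$ on both sides moves
$gz$ by $O(T^{1-\kappa_1})$. So it suffices to prove the same bounds for the
Haar measure.

Write $g=r_1b_tr_2$ with $r_1,r_2\in K$ and $t\geq0$. The Haar measure has
density $O(e^{\delta t})$, and
\[
gz=e^t\,\zeta(r_2)\,r_1v_++O(1)\,,
\]
where $v_+$ is an isotropic unit vector and $\zeta:K\to\KK$ is a nonzero
analytic function. The orbit $Kv_+$ is a compact manifold of dimension
$\Delta-2$, which spans $V$ over $\RR$.

The functions $(r_1,r_2)\mapsto\ell(\zeta(r_2)r_1v_+)$ form a compact set of
nonzero elements in a finite dimensional space of analytic functions on the
connected manifold $K\times K$. By van der Corput's sublevel set estimate, each
is at most $\epsilon$ in absolute value on a set of measure
$O(\epsilon^{\kappa_2})$, for some $\kappa_2>0$. Treating separately
$e^t\leq\sqrt\epsilon\,T$ and $e^t>\sqrt\epsilon\,T$ gives (1).

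For (2), we may assume that $\epsilon'=\epsilon T/|z'|$ is small and that
$|z'|=O(T)$. For a given $r_2$, the condition confines $t$ to an interval of
length $O(\epsilon')$, and $r_1v_+$ to a ball of radius $O(\epsilon')$. This
gives (2), if $\kappa\leq\kappa_1/\Delta$.
\end{proof}

\begin{lemm}\label{lem:lyap}
Let $k$ be a number field and let $\Ga_0$ be a finite index subgroup of $\Ga$
preserving a $k$-form of $V$. If $\Ga_0$ is unbounded at a place $w$ of $k$,
then there exists $c_0>0$ such that only $O(T^{\delta-c_0})$ elements
$\ga\in\Ga_0(T)$ satisfy $\|\ga\|_w\leq T^{c_0}$.
\end{lemm}

\begin{proof}
Let $\pi$ be the representation of $\Ga_0$ on $L^2(k_w^{n+1})$. Almost invariant
vectors would give an invariant probability measure on the projective space. By
Furstenberg's lemma \cite[\S 3.2]{Zim}, the group $\Ga_0$ would then be bounded
or virtually reducible, and it is neither.

Let $\phi$ be the indicator function of the unit ball. Since $\det\ga=1$, we
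have $(\pi(\ga)\phi,\phi)\geq C^{-1}\|\ga\|_w^{-C}$ for some $C>0$. By
\eqref{eq:unfold} and \eqref{eq:decay} for the lattice $\Ga_0$, the sum of these
coefficients over $\Ga_0(T)$ is $O(T^{\delta-\kappa_0})$. We take
$c_0=\kappa_0/(C+1)$.
\end{proof}

\section{Approximate groups containing orbit points}\label{sec:sums}

From now on, $T$ runs through a sequence tending to $+\infty$. All objects may
depend on $T$, unless they are called \emph{fixed}. The lattice, the vectors
$x,y$ and the exponents $u,s$ are fixed. We write $a\lesssim b$ if
$a\leq T^{o(1)}b$, and $a\approx b$ if $a\lesssim b\lesssim a$. Estimates
involving a parameter are uniform in this parameter.

For subsets $X,Y$ of a vector space, we write $X\prec Y$ if $X$ is covered by
$T^{o(1)}$ translates of $Y$, and $X\sim Y$ if $X\prec Y\prec X$. The relation
$\prec$ is transitive and preserved by linear maps. An \emph{approximate group}
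is a symmetric set $Y$, containing $0$ and possibly infinite, such that
$Y+Y\prec Y$. Symmetric convex bodies are examples. We use four standard facts,
for which we refer to \cite[Chap.~2]{TV}.

\begin{itemize}
\item[(A1)] If $Y,Y'$ are approximate groups, so is
$Y\wedge Y'=(Y-Y)\cap(Y'-Y')$. We have $X\prec Y\wedge Y'$ if and only if
$X\prec Y$ and $X\prec Y'$. Indeed, the intersection of a translate of $Y$ with
a translate of $Y'$ lies in a translate of $Y\wedge Y'$.

\item[(A2)] If $Y,Y'$ are finite approximate groups with $Y'\prec Y$ and
$\#Y'\gtrsim\#Y$, then $Y\sim Y'$. This follows from Ruzsa's covering lemma,
since $\#(Y+Y')\lesssim\#Y'$.

\item[(A3)] Let $N(Y,B)$ be the least number of translates of $B$ covering $Y$.
If $Y$ is a finite approximate group and $B$ is a symmetric convex body, then
$\#Y\approx N(Y,B)\;\#(Y\wedge B)$. One inequality is the pigeonhole principle.
For the other, add $Y\wedge B$ to a maximal $4B$-separated subset of $Y$.

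\item[(A4)] (Balog--Szemerédi--Gowers, with Ruzsa's inequalities.) Assume that
$X,Y,Z$ have $\lesssim N$ elements, and that $\gtrsim N^2$ pairs in $X\times Y$
have their sum in $Z$. Then there exists $X'\subset X$ such that $X'-X'$ is an
approximate group and $\#X'\approx\#(X'-X')\approx N$.
\end{itemize}

Let $u>0$. A subset $\F$ of $\Ga$ is \emph{large at scale $u$} if
$\|\ga\|\lesssim T^u$ for all $\ga\in\F$, and $\#\F\gtrsim T^{\delta u}$. Let
$z\neq0$ be fixed and let $\ell$ be any real linear form of norm $1$. By Lemma
\ref{lem:count} (1),
\begin{equation}\label{eq:half}
\text{at least half of the elements $\ga\in\F$ satisfy }|\ell(\ga z)|\gtrsim T^u\,.
\end{equation}

\begin{lemm}\label{lem:large}
Let $\F$ be large at scale $u$, and let $z\in V$ be fixed and nonzero.

\emph{(1)} We have $\#(\F z)\gtrsim T^{\delta u}$. Let $e_1,\dots,e_m$ be a
fixed basis of a hyperbolic subspace. If $z$ and the $e_i$ have algebraic
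coordinates, then $(\langle\ga z,e_i\rangle)_{1\leq i\leq m}$ takes
$\gtrsim T^{\delta u}$ values for $\ga\in\F$.

\emph{(2)} The set $\F\F^{-1}$ is large at scale $2u$.

\emph{(3)} If $0<s<u$, there exist a set $\A$, large at scale $s$, and for
$a\in\A$ sets $\F_a$, large at scale $u-s$, such that $a\F_a\subset\F$.
\end{lemm}

\begin{proof}
(1) By \eqref{eq:half}, we may assume that $|\ga z|\gtrsim T^u$ on $\F$. Then
\eqref{eq:dist} gives
$d(\ga^{-1}p_*,D_z)\geq d(\ga^{-1}p_*,p_*)-o(\ln T)$. By negative curvature, the
closest point $p_\ga$ to $\ga^{-1}p_*$ in $D_z$ is at distance $o(\ln T)$ from
$p_*$. If $\ga z=\ga'z$, then $\ga^{-1}\ga'$ maps $p_{\ga'}$ to $p_\ga$, so that
$\|\ga^{-1}\ga'\|\lesssim1$. This proves the first claim.

Let $W$ be the span of the $e_i$. The space $W^\perp$ is positive definite of
real dimension $2$. Hence there is a real linear isomorphism $L:W^\perp\to\CC$,
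with algebraic coefficients, such that $q=L\overline L$ on $W^\perp$. The
numbers $\langle\ga z,e_i\rangle$ determine the component of $\ga z$ in $W$.
Since $q(\ga z)=q(z)$, they also determine the value of $L\overline L$ on its
component in $W^\perp$. If this value is zero, so is the component. Otherwise,
the divisor bound leaves $T^{o(1)}$ possibilities for it.

(2) Let $r=\max_\F\ln\|\ga\|$. If $g=\ga\ga'^{-1}$ with $\ga,\ga'\in\F$, then
$\ga p_*$ is at distance at most $r$ from both $p_*$ and $gp_*$. So it lies in a
ball of radius $r-\frac12\ln\|g\|+O(1)$ centered at their midpoint. The number
$n(g)$ of such expressions is thus $O(e^{\delta r}\|g\|^{-\delta/2})$, and
$\sum_gn(g)^2=O(r\,e^{2\delta r})$. The Cauchy--Schwarz inequality gives
$\#(\F\F^{-1})\gtrsim T^{2\delta u}$.

(3) Let $r=s\ln T$. We may assume that $\ln\|\ga\|\geq r$ on $\F$. Let $p_\ga$
now be the point of $[p_*,\ga p_*]$ at distance $r$ from $p_*$. Any unit ball
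contains $p_\ga$ for $\lesssim T^{\delta(u-s)}$ elements $\ga\in\F$. The
projection to $M$ of the ball of center $p_*$ and radius $r+1$ has fibers of
cardinality $O(e^{\delta r})$. The part of $M$ at distance more than $R$ from
the image of $p_*$ has volume $O(e^{-R})$. So the points $p_\ga$ at distance
more than $R$ from $\Ga p_*$ are covered by $O(T^{\delta s}e^{-R})$ unit balls.

For a suitable $R=o(\ln T)$, these points account for at most half of $\F$. The
other elements can be written $\ga=a\ga'$ with $\|a\|\lesssim T^s$ and
$\|\ga'\|\lesssim T^{u-s}$. There are $\lesssim T^{\delta s}$ choices for $a$,
and $\lesssim T^{\delta(u-s)}$ for $\ga'$. We take for $\A$ the set of those $a$
which occur at least half as often as the average.
\end{proof}

Let $\kappa$ be given by Lemma \ref{lem:count} for the vector $y$, and let
$\eta=\kappa/4$. The orbit of $y$ lies near a cone, but the next lemma shows
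that its differences spread in all directions.

\begin{lemm}\label{lem:diff}
If $\F$ is large at scale $u$ and $0<s\leq\eta u$, then
$N(\F y-\F y,\,B(T^{u-2s}))\gtrsim T^{2\Delta s}$.
\end{lemm}

\begin{proof}
Let $U=T^u$ and $\epsilon=T^{-2s}$. By \eqref{eq:half}, we may assume that
$|\ga y|\approx U$ on $\F$. By Lemma \ref{lem:count} (2), any ball of radius
$O(\epsilon U)$ then contains $\ga y$ for $\lesssim\epsilon^{\Delta-1}U^\delta$
elements $\ga\in\F$. Apply \eqref{eq:half} to the forms
$\Rea\langle\cdot,\ga'y\rangle$, suitably normalised. We see that at least half
of the pairs $(\ga,\ga')\in\F^2$ satisfy $|q(\ga y-\ga'y)|\gtrsim U^2$. Let $Uv$
be the difference given by one of these pairs, so that $|v|\lesssim1$ and
$|q(v)|\gtrsim1$. It suffices to prove that
$\lesssim\epsilon^\Delta U^{2\delta}$ pairs satisfy
$|\ga y-\ga'y-Uv|\leq2\epsilon U$.

For such a pair, the vector $z=\ga y/U$ satisfies $|z|\lesssim1$,
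$|q(z)|\lesssim\epsilon$ and $|q(z-v)|\lesssim\epsilon$. Write $z=\tau v+z'$
with $\tau\in\RR$ and $\Rea\langle z',v\rangle=0$. Then
$|\tau-\frac12|\lesssim\epsilon$ and $|q(z')+\frac14q(v)|\lesssim\epsilon$.
Rescaling $z'$, we see that $z$ is at distance $\lesssim\epsilon$ from a quadric
of dimension $\Delta-2$ which depends only on $v$. So $z$ lies in one of
$\lesssim\epsilon^{2-\Delta}$ balls of radius $\epsilon$. This leaves
$\lesssim\epsilon U^\delta$ choices for $\ga$, and then
$\lesssim\epsilon^{\Delta-1}U^\delta$ choices for $\ga'$.
\end{proof}

\begin{prop}\label{prop:growth}
Let $\F$ be large at scale $u$, and let $\G\subset V$ be a finite approximate
group such that $\F y\prec\G$.

\emph{(1)} We have $\#\G\gtrsim T^{\Delta u}$.

\noindent Assume furthermore that $\#\G\lesssim T^{\Delta u}$.

\emph{(2)} We have $\G\prec\G'$ for every approximate group $\G'$ such that
$\F y\prec\G'$.

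\emph{(3)} If $0<s\leq\eta u$, there exists a set $\A$, large at scale $s$, such
that for all $\ga\in\A\A^{-1}$,
\[
\ga\big(\G\wedge B(T^{u-2s})\big)\prec\G\,.
\]
\end{prop}

\begin{proof}
Let $0<s\leq\eta u$, and take $\A$ and the sets $\F_a$ from Lemma
\ref{lem:large} (3). For $a\in\A$, let
\[
B_a=aB(T^{u-s})\qquad\text{and}\qquad\G_a=a^{-1}(\G\wedge B_a)\,.
\]
By (A1), $\G_a$ is an approximate group and $\F_ay\prec\G_a$. The ellipsoid
$B_a$ has volume $\asymp T^{\Delta(u-s)}$ and contains a ball of radius
$\gtrsim T^{u-2s}$. It is therefore covered by $\lesssim T^{\Delta s}$ balls of
radius $T^{u-2s}$. Since $\F y-\F y\prec\G$, Lemma \ref{lem:diff} gives
$N(\G,B_a)\gtrsim T^{\Delta s}$. Hence by (A3),
\begin{equation}\label{eq:descent}
\#\G_a\lesssim T^{-\Delta s}\,\#\G\,.
\end{equation}

(1) Take $s=\eta u$, and repeat the argument with $\F_a$ and $\G_a$. After $j$
steps, we obtain $\#\G\gtrsim T^{\Delta u(1-(1-\eta)^j)}$. This holds for every
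fixed $j$, which proves (1).

(2) By (1), we have $\#(\G\wedge\G')\gtrsim\#\G$. So
$\G\prec\G\wedge\G'\prec\G'$ by (A2).

(3) The sets $\F_a$ are large subsets of a common set with
$\lesssim T^{\delta(u-s)}$ elements. By the Cauchy--Schwarz inequality, we may
shrink $\A$, keeping it large, and find $a_0$ such that $\F_a\cap\F_{a_0}$ is
large for all $a\in\A$. By \eqref{eq:descent}, Assertion (2) applies at scale
$u-s$ to this intersection, and gives $\G_a\sim\G_{a_0}$. Since
$B(T^{u-2s})\prec B_a$, we have for all $a,a'\in\A$
\[
a'a^{-1}\big(\G\wedge B(T^{u-2s})\big)\prec a'\G_a\prec a'\G_{a'}\prec\G\,.\qedhere
\]
\end{proof}

\section{Polynomial growth and heights}\label{sec:ring}

A box with $S^\nu$ elements in a ring of $\Sigma$-integers has the property that
its polynomial images of degree $j$ have $O(S^{\nu j})$ elements. We prove that,
conversely, a set with this growth fills a box up to a small power of $S$.

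\begin{prop}\label{prop:ring}
Let $k$ be a number field, let $\Sigma$ be a nonempty finite set of its places,
and let $c_0,C_0>0$. There exists $C_1>0$ such that the following holds for
every fixed integer $i\geq C_1$. Let $S$ be a fixed positive power of $T$, let
$\Lambda\subset k$ be a finite set containing $0$ and $1$, and let
$P_w=\max_{\lambda\in\Lambda}|\lambda|_w$. Assume that
\begin{itemize}
\item[\emph{(a)}] $S^{c_0}\leq P_w\leq S^{C_0}$ for $w\in\Sigma$, and the $P_w$
for $w\notin\Sigma$ have fixed upper bounds, almost all equal to $1$;
\item[\emph{(b)}] $\#\Lambda\gtrsim S^\nu$;
\item[\emph{(c)}] every fixed polynomial over $k$ of degree at most $i+1$, in
any number of variables, takes $\lesssim S^{\nu(i+1)}$ values when its variables
range over $\Lambda$.
\end{itemize}
Then $\prod_{w\in\Sigma}P_w^{d_w}\leq S^{\nu+C_1/i}$ when $T$ is large enough.
\end{prop}

\begin{proof}
We embed $k$ in $\prod_{w\in\Sigma}k_w$, endowed with the supremum norm. Let
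$\B(\rho)$ be the closed ball of radius $\rho$ centered at $0$, and let
$\B=\B(1)$. By (a) and the product formula, there exists $C_2$, depending only
on $k,\Sigma,C_0$, such that for large $T$,
\begin{equation}\label{eq:liouville}
\#\Lambda\leq S^{C_2}\quad\text{and}\quad|\beta|_w\geq S^{-C_2}
\quad\text{for all nonzero }\beta\in\Lambda-\Lambda\text{ and }w\in\Sigma\,.
\end{equation}
Let $\rho=2S^{C_2}$. We assume that $c_0(i-1)>C_2$.

We make some choices by weak approximation. For $w\in\Sigma$, take
$\lambda_w\in\Lambda$ with $|\lambda_w|_w=P_w$, and a fixed $t_w\in k$ with
$|t_w|_w\geq1$ and $|t_w|_{w'}\leq\frac1{2\#\Sigma}$ at the other places
$w'\in\Sigma$. Then $\lambda_0=\sum t_w\lambda_w$ satisfies
$|\lambda_0|_w\asymp P_w$ for all $w\in\Sigma$. Fix also a nonzero
$\theta\in k\cap\B(\frac12)$, and a finite set $\Theta\subset k$ such that
$\B\subset\Theta+\theta\B$.

Let $X$ be the set of products of $i$ elements of $\Lambda$. By (b) and the
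divisor bound, $\#X\gtrsim S^{\nu i}$. Let
\[
\R=\{\alpha/\beta:\alpha\in X-X,\ \beta\in\Lambda-\Lambda,\ \beta\neq0\}\,.
\]

\noindent\textbf{Claim.} \emph{If $r\in\R\cap\lambda_0^{i-1}\B(3)$ and
$t\in\Theta$, then $r'=t\lambda_0^{i-1}+\theta r$ lies in $\R+\B(\rho)$.}

\smallskip
Write $r=\alpha/\beta$ as above. Then
$\beta r'=t\lambda_0^{i-1}\beta+\theta\alpha$ is a value of a fixed polynomial
of degree $i$ on $\Lambda$. Let $Y=X+r'\Lambda$, so that
$Y\subset\lambda_0^i\B(C)$ for some fixed $C\geq1$. Let $N=N(Y,\B)$ and
$N_0=N(\Lambda,\beta\B)$. Multiplying the radius of a ball by a fixed factor
changes covering numbers by a bounded factor. So we can choose
\begin{itemize}
\item $Z_1\subset\Lambda$ with $\gtrsim N_0$ elements, whose nonzero differences
lie outside $\beta\B(4C)$;
\item $Z_2\subset Y$ with $\gtrsim N$ elements, whose nonzero differences lie
outside $\B(2)$;
\item $Z_3\subset\Lambda$ with at least $\#\Lambda/N_0$ elements, whose
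differences lie in $\beta\B(2)$.
\end{itemize}
The sum $\lambda_0^iZ_1+\beta Z_2+Z_3$ is direct. Indeed, the differences of
$\beta Z_2+Z_3$ lie in $\lambda_0^i\beta\B(4C)$, so an element of the sum
determines its first term. It then determines its second term, by the choice of
$Z_2$ and $Z_3$. This sum consists of values of a fixed polynomial of degree
$i+1$ on $\Lambda$. By (b) and (c), we get $N\lesssim S^{\nu i}$.

Thus the $\gtrsim S^{\nu(i+1)}$ pairs $(\xi,\lambda)\in X\times\Lambda$ have
their values $\xi+r'\lambda$ in $\lesssim S^{\nu i}$ translates of $\B$. By (a),
a translate of $\B$ contains $O(1)$ elements of $X$, since their differences
have bounded height. Hence two pairs $(\xi,\lambda)$ and $(\xi',\lambda')$ with
$\lambda\neq\lambda'$ fall in the same translate. By \eqref{eq:liouville}, the
element $r'$ is within $\rho$ of $(\xi'-\xi)/(\lambda-\lambda')\in\R$. This
proves the claim.

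\smallskip
Let $\B'=\lambda_0^{i-1}\B$, which contains $\B(2\rho)$ for large $T$. Let us
prove by induction that for all $j\geq0$,
\[
\B'\subset\R+\theta^j\B'+\B(2\rho)\,.
\]
This holds for $j=0$, since $0\in\R$. Write an element of $\B'$ as
$t\lambda_0^{i-1}+\theta z$, with $t\in\Theta$ and $z\in\B'$. By induction,
$z\in r+\theta^j\B'+\B(2\rho)$ for some $r\in\R$, and necessarily
$r\in\lambda_0^{i-1}\B(3)$. The claim and the inclusion
$\theta\B(2\rho)\subset\B(\rho)$ complete the induction step.

Taking $j$ large, we see that $\B'$ is covered by $\#\R$ balls of radius
$3\rho$. By (c) and \eqref{eq:liouville}, we have
$\#\R\lesssim S^{\nu(i+1)+2C_2}$. Comparing Haar measures gives
\[
\Big(\prod_{w\in\Sigma}P_w^{d_w}\Big)^{i-1}\lesssim S^{\nu(i+1)+C_3}\,,
\]
where $C_3$ depends only on $k,\Sigma,C_0$. The result follows.
\end{proof}

\section{Distinct lengths of common perpendiculars}\label{sec:proof}

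\subsection{Proof of Theorem \ref{theo:coef}}

Let $f(\ga)=\langle\ga y,x\rangle$, and assume that the conclusion fails. Then
there exist a sequence $T\to+\infty$ and subsets $Z\subset\Ga(T)$ such that
\begin{equation}\label{eq:hyp}
\#Z=o(T^\delta)\qquad\text{and}\qquad
\#\{|f(\ga)|:\ga\in\Ga(T)-Z\}\lesssim T^\nu\,.
\end{equation}
We have to prove that $\Ga$ has an arithmetic structure for which $x$ and $y$
are rational.

\medskip\noindent\textbf{Step 1: reduction to algebraic vectors.}
Scale $x$ and $y$ so that each has a coordinate equal to $1$. Let $\mathbb A$ be
the field of real algebraic numbers, and let $R$ be the $\mathbb A$-algebra
generated by the real and imaginary parts of the coordinates of $x$ and $y$. A
homomorphism of $\mathbb A$-algebras $R\to\mathbb A$ maps $x,y$ to nonzero
algebraic vectors $x',y'$. It maps $|f(\ga)|^2$ to $|\langle\ga y',x'\rangle|^2$,
so that \eqref{eq:hyp} also holds for $x',y'$.

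Assume that one of these generators $\tau$ is transcendental. The values of
$\tau$ at the real points of $\operatorname{Spec}R$ form a semi-algebraic set
defined over $\mathbb A$. This set contains a transcendental number, hence an
interval. By the Tarski--Seidenberg principle, we may choose the homomorphism so
that the image of $\tau$ is not in $F(\sqrt{-1})$. By Lemma \ref{lem:crit},
rational lines are defined over $F$. So $x'$ and $y'$ are not both rational.

It therefore suffices to treat algebraic $x,y$. We enlarge $F$ so that it
contains their coordinates. If $\KK=\CC$, we apply the divisor bound to
$|f|^2=f\overline f$. In both cases, we obtain
\begin{equation}\label{eq:hyp2}
\#f(\Ga(T)-Z)\lesssim T^\nu\,.
\end{equation}

\medskip\noindent\textbf{Step 2: a short linear relation.}
We claim that there exist fixed vectors $e_0,e_1,\dots,e_m\in\Ga x$ such that
$e_1,\dots,e_m$ is a basis of a hyperbolic subspace and
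\begin{equation}\label{eq:rel}
e_0=c_1e_1+\dots+c_me_m\qquad\text{with }c_1c_2\neq0\,.
\end{equation}
We first find a hyperbolic subspace $W$ of dimension $m$ containing $m+1$
pairwise nonproportional vectors of $\Ga x$.

Assume that $\dim_\RR M\geq5$. Let $j=n+2-m$, which is $3$ if $\KK=\RR$ and $2$
if $\KK=\CC$. The assumption on the dimension says exactly that $\nu j<\delta$.
Fix linearly independent vectors $y_i=g_iy\in\Ga y$ for $1\leq i\leq j$. Let $Y$
be their span, and let $\ell$ be a nonzero real linear form vanishing on $Y$. By
Lemma \ref{lem:count} (1), for some fixed $\epsilon>0$, there are $\gg T^\delta$
elements $\ga$ such that
\[
\ga^{-1}g_i\in\Ga(T)-Z\ \text{ for all }i,\qquad
|\ell(\ga x)|\geq\epsilon T,\qquad|\langle y_1,\ga x\rangle|\geq\epsilon T\,.
\]
They give $\gtrsim T^\delta$ vectors $v=\ga x$, by Lemma \ref{lem:large} (1). By
\eqref{eq:hyp2}, the $j$-tuple $(\langle y_i,v\rangle)_i$ takes
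$\lesssim T^{\nu j}$ values. So for large $T$, some $m+1$ of these vectors have
the same $j$-tuple. They are pairwise nonproportional, and they all define the
same subspace $P=v^\perp\cap Y$, of dimension $j-1$.

As $T\to+\infty$, the vectors $v/|v|$ accumulate only at isotropic vectors $\xi$
with $\xi\notin Y$ and $\xi\not\perp Y$. For such $\xi$, the space
$\xi^\perp\cap Y$ is positive definite, and this is an open condition. So $P$ is
positive definite for large $T$. We fix one such $T$, and take $W=P^\perp$.

Assume now that $\dim_\RR M=4$ and that $M$ has a cusp, given by an isotropic
vector $\xi$. Let $h\in\Ga-\{1\}$ be a unipotent element fixing $\xi$, chosen in
the center of the Heisenberg group if $\KK=\CC$. Take $v\in\Ga x$ with
$\langle v,\xi\rangle\neq0$. The vectors $h^iv$ are pairwise nonproportional.
They span a subspace $W$ of dimension $3=m$ if $\KK=\RR$, and $2=m$ if
$\KK=\CC$. It contains $v$ and $\xi$, hence is hyperbolic.

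In both cases, let $e_0,\dots,e_r$ be a minimal dependent set among these $m+1$
vectors, so that $2\leq r\leq m$. If $r=m$, the claim is proved. Otherwise, by
Lemma \ref{lem:count} (1), we can complete $e_1,\dots,e_r$ to independent
vectors $e_1,\dots,e_m$ of $\Ga x$ with $|\langle e_1,e_m\rangle|>|q(x)|$. The
plane spanned by $e_1$ and $e_m$ is then hyperbolic, and the claim follows.

\medskip\noindent\textbf{Step 3: approximate groups of values.}
For $e\in V$, let $\ell_e=\langle\cdot,e\rangle$. Let $E$ be a fixed finite
subset of $\Ga x$. We claim that there exist a set $\F$, large at scale $1$, and
approximate groups $H_e\subset F$, such that for all $e\in E$,
\begin{equation}\label{eq:He}
\#H_e\approx T^\nu\qquad\text{and}\qquad\ell_e(\F y)\prec H_e\,.
\end{equation}
Furthermore, $H_e$ consists of differences of elements of $f(\Ga(T))$.

Write each $e\in E$ as $g_ee_1$ with $g_e\in\Ga$. Note that
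$\ell_{gx}(\ga y)=f(g^{-1}\ga)$. By \eqref{eq:hyp2}, there is a set $\F$, large
at scale $1$, such that the finitely many forms $\ell_{g_ee_i}$ map $\F y$ into
$f(\Ga(T)-Z)$. We now shrink $\F$ once for each $e\in E$.

Let $f_i(\ga)=\ell_{g_ee_i}(\ga y)$ for $0\leq i\leq m$. Each $f_i$ takes
$\lesssim T^\nu$ values on $\F$. By Lemma \ref{lem:large} (1), we may assume
that $(f_1,\dots,f_m)$ is injective on $\F$. After discarding the small fibers
of $f_1$, we may also assume that each of its nonempty fibers has
$\gtrsim T^{\delta-\nu}$ elements.

Since $\delta=\nu m$, the functions $f_3,\dots,f_m$ are constant on some subset
of $\F$ with $\gtrsim T^{2\nu}$ elements. On this subset, the pairs $(f_1,f_2)$
are distinct. By \eqref{eq:rel}, the function
$\overline{c_1}f_1+\overline{c_2}f_2$ differs there from $f_0$ by a constant. So
(A4) gives a subset $X'$ of $f_1(\F)$ such that $H_e=X'-X'$ is an approximate
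group and $\#X'\approx\#H_e\approx T^\nu$. We replace $\F$ by the large set
$\F\cap f_1^{-1}(X')$. This proves the claim.

\medskip\noindent\textbf{Step 4: the field of definition.}
Complete $e_1,\dots,e_m$ to a basis $e_1,\dots,e_{n+1}$ of $V$ contained in
$\Ga x$. Choose $e_*\in\Ga x$ whose coordinates in this basis are all nonzero.
Let $E$ consist of $x$, of $e_1,\dots,e_{n+1},e_*$, and of the images of these
$n+2$ vectors under a finite generating set of $\Ga$. Take $\F$ and the sets
$H_e$ as in Step 3.

We use from now on the coordinates $z_1,\dots,z_{n+1}$ on $V$ such that $z_i$ is
a multiple of $\ell_{e_i}$ and $\ell_{e_*}=\sum z_i$. The approximate group
\[
\G=\{z\in V:\ell_{e_i}(z)\in H_{e_i}\text{ for }1\leq i\leq n+1\}
\]
is then a product $H_1\times\dots\times H_{n+1}$, where $H_i$ is a fixed dilate
of $H_{e_i}$. We have $\F y\prec\G$ and $\#\G\approx T^{\nu(n+1)}=T^\Delta$.

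Let $e\in E$, and write $\ell_e=\sum\beta_iz_i$. Proposition \ref{prop:growth}
(2), applied with $\G'=\ell_e^{-1}(H_e)$, gives $\ell_e(\G)\prec H_e$. By (A2),
we have $\beta_iH_i\sim H_e$ whenever $\beta_i\neq0$. Taking $e=e_*$, we see
that every $H_i$ is equivalent to $H=H_{e_*}$, so that $\G\sim H^{n+1}$. For a
general $e\in E$, it follows that $(\beta_i/\beta_j)H\sim H$ whenever
$\beta_i\beta_j\neq0$.

Let $k\subset F$ be the field generated by all these ratios. The fixed elements
$c\in F$ with $cH\prec H$ form a ring, which is stable under inversion by (A2).
Hence
\begin{equation}\label{eq:stable}
cH\prec H\quad\text{for every fixed }c\in k\,.
\end{equation}

Every form $\ell_e$ with $e\in E$ is proportional to a form with coefficients in
$k$. So each generator of $\Ga$ maps a projective frame of the dual space
defined over $k$ to another one. Therefore every $\ga\in\Ga$ is the product of a
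scalar $\psi(\ga)\in F^*$ and an element of $\operatorname{GL}_{n+1}(k)$. The
homomorphism $\psi:\Ga\to F^*/k^*$ is killed by $n+1$, since $\det\ga=1$. As
$\Ga$ is finitely generated, its kernel $\Ga_0$ has finite index. It preserves
the $k$-form $V_k=k^{n+1}$.

\medskip\noindent\textbf{Step 5: there is only one unbounded place.}
Let $\Sigma$ be the finite set of places of $k$ at which $\Ga_0$ is unbounded.
It contains $w_0$. We have $d_{w_0}=\nu$, since $k$ contains nonreal traces when
$\KK=\CC$. Assume for a contradiction that $\Sigma\neq\{w_0\}$.

Let $c_0>0$ satisfy Lemma \ref{lem:lyap} for all $w\in\Sigma$. By Lemma
\ref{lem:height}, there exists $C_0$ such that $\|\ga\|_w\leq\|\ga\|^{C_0-1}$
for all $w\in\Sigma$ and all $\ga\in\Ga_0$ of large norm. Let $C_1$ be given by
Proposition \ref{prop:ring}. Fix an integer $i\geq C_1$ such that $C_1/i<c_0$.
Then fix $s\in\,]0,\eta]$ such that $2s(i+1)\leq\frac12$, and let $S=T^{2s}$.

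Let $\A$ be given by Proposition \ref{prop:growth} (3) for $u=1$. After passing
to a large subset contained in one coset of $\Ga_0$, we have
$\A\A^{-1}\subset\Ga_0$. This set is large at scale $2s$, by Lemma
\ref{lem:large} (2). Let $\Lambda\subset k$ consist of $0$, $1$ and all the
entries of the matrices in $\A\A^{-1}$. We check the assumptions of Proposition
\ref{prop:ring}.

Assumption (a) follows from the choice of $\Sigma$, $c_0$ and $C_0$, since a
large set cannot lie in the exceptional set of Lemma \ref{lem:lyap}. We also
have $P_{w_0}\approx S$. For (b), apply Lemma \ref{lem:large} (1) to the first
basis vector of $V_k$ and to $e_1,\dots,e_m$. It shows that $m$ given entries
take $\gtrsim S^\delta$ joint values on $\A\A^{-1}$. So
$\#\Lambda\gtrsim S^{\delta/m}=S^\nu$.

Let us prove (c). For $j\geq0$, let $H^{(j)}=H\wedge B(TS^{-j})$, the ball being
taken in $\KK$. Since $H\prec B(T)$, we have $H^{(0)}\sim H$, and (A3) gives
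$\#H^{(j)}\gtrsim T^\nu S^{-\nu j}$. Read entry by entry, Proposition
\ref{prop:growth} (3) says that $\lambda H^{(1)}\prec H$ for all
$\lambda\in\Lambda$. Since $|\lambda|\lesssim S$, we deduce from (A1) that
\[
\lambda H^{(j+1)}\prec H^{(j)}\quad\text{for all }\lambda\in\Lambda
\text{ and fixed }j\geq0\,.
\]
Let $\Omega$ be the set of values on $\Lambda$ of a fixed polynomial over $k$ of
degree at most $i+1$, and let $H'=H^{(i+1)}$. By the last formula and
\eqref{eq:stable}, we have $\omega H'\prec H$ for all $\omega\in\Omega$. So
$\omega$ maps $\gtrsim\#H'$ elements of $H'$ into a single translate of $H$.
Note that $\#H'\gtrsim T^{\nu/2}$. Taking differences, we find $\gtrsim\#H'$
nonzero elements $h\in H'-H'$ such that $\omega h\in H-H$. Counting the pairs
$(\omega,h)$ with $\omega\neq0$ by the divisor bound gives
\[
\#\Omega\;\#H'\lesssim\#(H-H)\approx T^\nu\,.
\]
Hence $\#\Omega\lesssim S^{\nu(i+1)}$, which is (c).

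Proposition \ref{prop:ring} now gives
\[
S^{\nu+c_0}\lesssim\prod_{w\in\Sigma}P_w^{d_w}\leq S^{\nu+C_1/i}\,,
\]
which contradicts the choice of $i$. Hence $\Sigma=\{w_0\}$.

\medskip
By Lemma \ref{lem:crit}, the pair $(k,V_k)$ is an arithmetic structure for
$\Ga$. Since $x\in E$, the form $\ell_x$ is proportional to a form defined over
$k$, so that $x$ is rational. We have
$|\langle\ga y,x\rangle|=|\langle\ga^{-1}x,y\rangle|$, so Assumption
\eqref{eq:hyp} is symmetric in $x$ and $y$. Thus $y$ is rational too, and by
Lemma \ref{lem:crit}, it is so for the same structure. Theorem \ref{theo:coef}
is proved. \qed

\subsection{Proof of Theorem \ref{theo:main}}

Choose $x,y\in V$ such that $A^-$ and $A^+$ are the images in $M$ of $D_x$ and
$D_y$. The lengths of the common perpendiculars are the positive numbers among
the distances $d(D_x,\ga D_y)$, for $\ga\in\Ga$. For lower bounds, we may
replace $\Ga$ by a lattice of $G$ projecting onto one of its finite index
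subgroups.

By Lemma \ref{lem:count} (1), all but $o(T^\delta)$ elements $\ga\in\Ga(T)$
satisfy $|f(\ga)|>R_0$. By \eqref{eq:dist}, distinct values of $|f|$ on these
elements give distinct lengths, which are at most $\ln T+O(1)$. So Assertion (2)
follows from Theorem \ref{theo:coef}.

Assume now that $(k,V_k)$ is an arithmetic structure and that $x,y$ are
rational, hence algebraic after scaling. As at the end of Step 2, choose
$e_1,\dots,e_m\in\Ga x$ spanning a hyperbolic subspace of dimension $m$. Apply
Lemma \ref{lem:large} (1) to the elements $\ga\in\Ga(T)$ such that
$|\langle\ga y,e_i\rangle|>R_0$ for all $i$. One of these $m$ coefficients takes
$\gtrsim T^\nu$ values, and so does its modulus, by the divisor bound. Hence
$\N(t)\geq e^{\nu t-o(t)}$.

It remains to prove bounded clustering, for the full group $\Ga$. Let $\Ga_0$ be
a normal subgroup of finite index preserving an $\mathscr O_k$-lattice of $V_k$.
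Since $\Ga$ normalises $k[\Ga_0]$, it permutes the rational lines, by Lemma
\ref{lem:crit}. Splitting $\Ga$ into finitely many cosets and rescaling, it
suffices to consider the numbers $|\langle\ga y,x\rangle|$ for $\ga\in\Ga_0$,
where $x,y\in V_k$ and the form is $k$-valued.

The numbers $\pm|\langle\ga y,x\rangle|^\nu$ then lie in a fixed fractional
ideal of the totally real field $k\cap\RR$. Their other conjugates are bounded,
by the Cauchy--Schwarz inequality for the definite conjugate forms. The norm of
a nonzero difference of two of them is bounded from below, so they form a
uniformly discrete subset of $\RR$. Finally, $\varphi^\nu$ varies by $O(1)$ on
$[t,t+e^{-\nu t}]$. By \eqref{eq:dist}, this interval contains $O(1)$ lengths.
In particular $\N(t)=O(e^{\nu t})$, and Assertion (1) is proved. \qed

\end{document}
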